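# The optimal stable range for the cohomology of spaces of smooth hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge2$. We prove that the first nonzero reduced rational cohomology group of the moduli space of smooth hypersurfaces of degree $d$ in $\mathbf P^n$ lies in degree $3nd+O_n(1)$. In degrees $3nd+O_n(1)$ the cohomology contains the Galois representations of all level one cuspidal eigenforms of weight $2\lfloor 3d/4\rfloor+2$. The stable range $3nd-O(1)$ holds for hypersurface sections of every smooth projective variety of dimension $n$.

## 1. Introduction

Let $X\subset\mathbf P^M$ be a smooth connected complex projective variety of dimension $n\ge2$. Put $V=H^0(X,\mathcal O(d))$ and $N=\dim V$. Let $\Sigma\subset V$ be the discriminant, and let $U_d=V\setminus\Sigma$. For $X=\mathbf P^n$ and $d\geq3$, the quotient $\mathcal M_{d,n}=U_d/\mathrm{GL}_{n+1}$ is the moduli space of smooth hypersurfaces. Peters and Steenbrink [PS] proved that
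$$H^*(U_d;\mathbf Q)\cong H^*(\mathcal M_{d,n};\mathbf Q)\otimes H^*(\mathrm{GL}_{n+1};\mathbf Q).$$

### Previous results

For very small $d$, Vassiliev's method computes this cohomology from a list of all possible singular sets [Va]. Tommasi's computation for quartics with an odd theta characteristic [T1] is of this kind. For large $d$ the following was known.

* Tommasi [T2] proved that $H^i(\mathcal M_{d,n};\mathbf Q)=0$ for $0<i<(d+1)/2$.
* Aumonier [Au] and Das–Howe [DH] proved stability for every $X$, as conjectured by Vakil and Wood [VW]. The range in [Au] also has slope $1/2$ in $d$.
* I. Banerjee [Ba] studied the class of $U_d$ in the Grothendieck ring. He proved that Cayley–Bacharach sets lie on curves of low degree. For $\mathbf P^n$ he identified an error term coming from plane cubics, and for $d\equiv1\bmod4$ he related it to the cohomology of $\mathcal M_{1,1}$.

Banerjee remarks that his techniques would give the cohomological range $nd/2$. He leaves open the optimal range and a cohomological version of his error term. We settle both questions, the first up to an additive constant.

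### New results

Call a reduced curve *elementary* if it is a smooth rational curve, or a union of two smooth rational curves meeting transversally in at most one point. Let $e(X)$ be the least degree of a non-elementary reduced curve in $X$. We always have $e(X)\ge3$, and $e(\mathbf P^n)=3$.

**Theorem A.** *There is a constant $C=C(X)$ such that, in degrees*
$$i<n\,e(X)\,d-C,$$
*the graded vector space $H^*(U_d;\mathbf Q)$ agrees with the free graded-commutative algebra on $H^*(X;\mathbf Q)$, where $H^j(X)$ is placed in degree $j+1$.*

Let $T_k(q)$ and $T'_k(q)$ be the traces of $\mathrm{Frob}_q$ on Deligne's representations attached to $S_k(\mathrm{SL}_2(\mathbf Z))$ and $S_k(\Gamma_0(2))$. For odd prime $q$ these are traces of Hecke operators.

**Theorem B.** *Let $X=\mathbf P^n$ and $\kappa=2\lfloor3d/4\rfloor+2$. There is a constant $C=C(n)$ such that the following hold for $d\ge C$.*

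1. *$H^i(\mathcal M_{d,n};\mathbf Q)=0$ for $0<i<3nd-C$.*
2. *For every eigenform $g\in S_\kappa(\mathrm{SL}_2(\mathbf Z))$, a Tate twist of its Galois representation is a subquotient of $H^i(U_{d,\overline{\mathbf Q}};\overline{\mathbf Q}_\ell)$ for some $i$ with $|i-3nd|\le C$. Hence the first nonzero reduced cohomology group of $\mathcal M_{d,n}$ lies in degree $3nd+O_n(1)$.*
3. *Fix $d$ and a prime $p>C$. As $q\to\infty$ through powers of $p$,*
$$\frac{\#U_d(\mathbf F_q)}{q^N}=\prod_{i=1}^{n+1}(1-q^{-i})+q^{-m}\Big(\Theta(q)+O\big(q^{(\kappa-3)/2}\big)\Big).$$
*Here $m=(n+1)(\kappa-1)-3n-2-c$, and $c$ and $\Theta$ are given below. In particular, $\#U_d(\mathbf F_q)$ is not a polynomial in $q$.*

| $d \bmod 4$ | $c$ | $\Theta$ |
|---|---|---|
| 0 | $3$ | $T_\kappa$ |
| 1 | $1-n$ | $-T_\kappa$ if $n=2$; $\;-T_\kappa-q^{-1}T_{\kappa+2}$ if $n\ge3$ |
| 2 | $1$ | $T_\kappa+T'_\kappa$ |
| 3 | $2$ | $T_\kappa$ |

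Part 3 is a point-counting counterpart of Banerjee's error term, for all large $d$. Our calculation is independent of his, and for $d\equiv1\bmod 4$ our leading term is not identical to the one stated in [Ba]. We do not determine the constant $C$.

### Method

We apply the Fourier transform to a truncated Vassiliev complex, in the spirit of the geometric circle method of Browning and Sawin [BS]. The unstable part is then supported on linear relations among singularity conditions, and every relation determines a curve. Elementary curves contribute nothing. A curve of degree $e$ contributes only in degrees at least $ned-O(1)$, apart from classes created by the truncation. We show that those classes die after boundedly many steps in the tower of truncations.

## 2. Conventions

Spread $X$ out over a finitely generated subring of $\mathbf C$. After localizing, its reductions are smooth, have the same Betti numbers as $X$, and contain no non-elementary curve of degree less than $e_0:=e(X)$. For each $d$, generic base change identifies the Betti numbers of $U_d$ with those of a general reduction. We may therefore work over $\overline{\mathbf F}_p$, provided our constants do not depend on the reduction.

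*Bounded*, and $O(1)$, mean bounded in terms of the original $X$ alone. We assume that $d$ and $p$ exceed a bounded constant. Reduced curves of bounded degree, with boundedly many marked points, form a family of finite type over the base ring. After stratification and finite base change, so do their components and normalizations. Thus the constants coming from Serre vanishing on such curves are bounded. Fix
$$\alpha=ne_0+1,\qquad\beta=(n+1)(\alpha+1).$$

We use constructible complexes with coefficients in $\Lambda=\overline{\mathbf Q}_\ell$. We work in the usual $\infty$-categorical enhancement, so that fibres and symmetric powers are functorial. We write $1_Y$ for the constant sheaf on $Y$ extended by zero, and $\langle a\rangle=(a)[2a]$.

For a complex $A$, put $H_i(A)=H^{-i}(A)$, and write $\operatorname{conn}A\ge c$ if $H_i(A)=0$ for $i<c$. For an affine space $W$, put
$$\textstyle\int_W=R\Gamma_c(W,-)\langle\dim W\rangle.$$
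Then $H_i(\int_V1_{U_d})=H_i(U_d)$. If all stalks of $G$ have $\operatorname{conn}\ge c$, then so does $\int_WG$.

Let $\mathrm{Conf}_kY$ be the space of $k$-element subsets of $Y$, with its sign local system $\mathrm{sgn}$. The diagonals of $Y^k$ do not contribute to the sign part of its cohomology, so
$$R\Gamma_c(\mathrm{Conf}_kY,\mathrm{sgn})=\textstyle\bigwedge^kR\Gamma_c(Y).\tag{2.1}$$
This vanishes if $Y=\mathbf A^1$ and $k\ge2$. It lies in degrees at most $k+1$ if $Y$ is an irreducible curve.

Let $J$ be the rank $n+1$ bundle of first jets of $\mathcal O(d)$. For a finite set $Z\subset X$, put
$$J_Z=\bigoplus_{x\in Z}J_x,\qquad V_Z=\ker(V\to J_Z),\qquad R(Z)=\ker(J_Z^*\to V^*),\qquad \delta(Z)=\dim R(Z).$$
Thus $\dim V_Z=N-(n+1)|Z|+\delta(Z)$. A *distribution* is an element of $\bigoplus_{x\in X}J_x^*$. A *relation* is a distribution that annihilates $V$.

## 3. Relations and curves

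Let $\Gamma\subset X$ be a reduced curve of bounded degree, with components $\Gamma_i$. Choose a bounded set $\Delta\subset\Gamma$ containing the singular points and a point of every component. Put
$$\Gamma_i^\circ=\Gamma_i\setminus\Delta,\qquad d_i=d\deg\Gamma_i.$$
Let $\nu_i:C_i\to X$ be the normalization of $\Gamma_i$, and let $\mathcal N_i=\ker(\nu_i^*\Omega_X\to\Omega_{C_i})$. This bundle has rank $n-1$. If $f|_{C_i}=0$, then $df|_{C_i}$ is a section of $\mathcal N_i(d)$.

**Lemma 3.1.** *There are effective divisors $\mathfrak m_i$ of bounded degree with support $\nu_i^{-1}\Delta$, and subspaces $V_i\subset V$, with the following properties.*

*(a) Elements of $V_i$ are singular along $\Delta$ and along $\Gamma_j$ for all $j\ne i$.*

*(b) The map $f\mapsto f|_{C_i}$ sends $V_i$ onto $H^0(\mathcal O_{C_i}(d)(-\mathfrak m_i))$. The map $f\mapsto df|_{C_i}$ sends its kernel onto $H^0(\mathcal N_i(d)(-\mathfrak m_i))$.*

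*Proof.* Put $\mathfrak a_i=I_\Delta^2\cap\bigcap_{j\ne i}I_{\Gamma_j}^2$. The maps $\mathfrak a_i\to\nu_{i*}\mathcal O_{C_i}$ and $\mathfrak a_i\cap I_{\Gamma_i}\to\nu_{i*}\mathcal N_i$ are surjective away from $\Delta$. Choose $\mathfrak m_i$ so that their images contain $\nu_{i*}\mathcal O(-\mathfrak m_i)$ and $\nu_{i*}\mathcal N_i(-\mathfrak m_i)$. By Serre vanishing, bases of the two spaces in (b) lift to sections of $\mathfrak a_i(d)$ and $(\mathfrak a_i\cap I_{\Gamma_i})(d)$, respectively. Let $V_i$ be the span of these lifts. ∎

For $Z\in\mathrm{Conf}_k\Gamma_i^\circ$ there is an exact sequence
$$0\to\mathcal N_i(d)|_Z\to J_Z\to\mathcal O_{C_i}(d)|_{2Z}\to0.$$
Both spaces in (b) interpolate on any divisor in $\Gamma_i^\circ$ of degree at most $d_i-O(1)$. Hence
$$\operatorname{rank}(V_i\to J_Z)\ \ge\ \min(2k,\,d_i-O(1))+(n-1)\min(k,\,d_i-O(1)).\tag{3.1}$$
In particular, $V_i\to J_Z$ is onto for $k\le d_i/2-O(1)$.

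The next lemma is a variant of Banerjee's Cayley–Bacharach theorem [Ba]. We give a direct proof.

**Lemma 3.2.** *Let $r\ne0$ be a relation whose support $S$ has at most $\beta d$ points. Then $S$ lies on a reduced curve $\Gamma(r)\subset X$ of degree at most $3\beta$, each of whose components $\Gamma_i$ contains at least $d_i/2-O(1)$ points of $S$. Every curve of bounded degree containing $S$ contains $\Gamma(r)$.*

*Proof.* Fix $x\in S$. No form $g$ of degree at most $(d-1)/2$ vanishes on $S\setminus\{x\}$ but not at $x$. Indeed, the degree $d$ multiples of $g^2$ would have arbitrary jet at $x$ and zero jets on $S\setminus\{x\}$.

Choose a bounded $j$ with $\binom{j+2}2>8\beta j$. Take a maximal collection of disjoint subsets of $S\setminus\{x\}$, each of size $8\beta j$ and each lying on a hypersurface of degree $j$ that misses $x$. These hypersurfaces have total degree at most $d/8$.

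The remaining set $S'\ni x$ imposes at most $8\beta j$ conditions on forms of degree $j$. Otherwise we could extend $x$ to an independent set of size $8\beta j+1$ and enlarge the collection. Let $B$ be the common zero locus of the degree $j$ forms through $S'$. A surface imposes at least $\binom{j+2}2$ conditions, so $\dim B\le1$. By Bézout, the components of $B$ have total degree at most $j^M$.

Let $B_x$ be the union of the components through $x$. The other components lie on a hypersurface of degree at most $j^M$ missing $x$. Use one hyperplane for each point of $S\cap B_x$ other than $x$. The first paragraph then gives
$$d/8+j^M+|S\cap B_x|>(d-1)/2.$$
So $x$ lies on an irreducible curve of degree at most $j^M$ containing at least $d/(4j^M)$ points of $S$. This curve lies in $X$ by Bézout.

Any $u$ distinct curves of this kind contain together at least $ud/(4j^M)-u^2j^{2M}$ points of $S$. For large $d$ this excludes $u=8\beta j^M$. Their union $\Gamma$ therefore has bounded degree, and it contains $S$.

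Each $\Gamma_i^\circ$ meets $S$. By Lemma 3.1(a), the part of $r$ supported on $\Gamma_i^\circ$ annihilates $V_i$. So (3.1) gives $|S\cap\Gamma_i^\circ|\ge d_i/2-O(1)$. Summing over $i$ gives $\deg\Gamma\le3\beta$. The last assertion follows from Bézout. ∎

Put $\Gamma(0)=\emptyset$. Let $\mathcal A_\Gamma$ be the set of distributions whose support lies in $\Gamma$ and meets every $\Gamma_i^\circ$. A relation $r$ as in Lemma 3.2 lies in $\mathcal A_\Gamma$ if and only if $\Gamma(r)=\Gamma$.

**Lemma 3.3.** *Let $\Gamma=\Gamma_1$ or $\Gamma=\Gamma_1\cup\Gamma_2$ be elementary of bounded degree. Choose $y\in\Gamma_1$, equal to the intersection point if there is one. For finite $Z\subset\Gamma$, the number $\delta(Z)$ does not change when the points of $Z_1=Z\cap(\Gamma_1\setminus y)$ move in $\Gamma_1\setminus y$.*

*Proof.* Write $I_i=I_{\Gamma_i}$. By Serre vanishing, we may replace $V$ by the sections of $(\mathcal O/\bigcap I_i^2)(d)$. For a set $Z_i\subset\Gamma_i$ of size $k_i$, let $W_i$ be the space of sections of $(\mathcal O/I_i^2)(d)$ that are singular along $Z_i$. There are two cases.

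* If $2k_i\le d_i$, then $W_i$ is an extension of $H^0(\mathcal O_{\Gamma_i}(d)(-2Z_i))$ by $H^0(\mathcal N_i(d)(-Z_i))$.
* If $2k_i>d_i$, then $W_i=H^0(\mathcal N_i(d)(-Z_i))$.

Since $\Gamma_i\cong\mathbf P^1$, the dimension of $W_i$ depends only on $k_i$. This proves the lemma unless there are two components meeting at $y$.

In that case take $Z_i=Z\cap(\Gamma_i\setminus y)$, and trivialize $\mathcal O(d)$ near $y$. Put $Q=\mathcal O/(I_1^2+I_2^2)$, and let $M_i\subset Q$ be the image of $W_i$. Sections glue exactly when they agree in $Q$. It therefore suffices to show that $\dim M_1$ and $\dim(M_1\cap M_2\cap\mathfrak b)$ do not change, where $\mathfrak b=I_y^2Q$ if $y\in Z$ and $\mathfrak b=Q$ otherwise.

In the first case above $M_i\supset I_iQ$, and in the second $M_i\subset I_iQ$. In both cases $I_iM_i\subset M_i$.

Move $Z_1$ to $Z_1'$. Let $\varphi$ be the function on $\Gamma_1$ with divisor $Z_1'-Z_1$ and $\varphi(y)=1$. Since $I_1+I_2=I_y$, there is a local unit $u\in1+I_2$ lifting $\varphi^2$ in the first case, or $\varphi$ in the second. Then $M_1'=uM_1$, while $uM_2=M_2$ and $u\mathfrak b=\mathfrak b$. ∎

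## 4. Cancellation in ray classes

Let $C$ be a smooth connected projective curve of bounded genus. Let $\mathfrak m\ne0$ be an effective divisor of bounded degree, and put $C^\circ=C\setminus\mathfrak m$. Let $\mathrm{Pic}^k_{\mathfrak m}$ parametrize line bundles of degree $k$ trivialized along $\mathfrak m$. Consider the ray class map
$$a:\mathrm{Conf}_kC^\circ\to\mathrm{Pic}^k_{\mathfrak m}.$$

The following is a cohomological form of square-root cancellation for the Möbius function. Sawin [Sa] proved estimates of this type on the affine line.

**Proposition 4.1.** *For every locally closed $Y\subset\mathrm{Pic}^k_{\mathfrak m}$, we have $H^i_c(a^{-1}Y,\mathrm{sgn})=0$ for $i>k+O(1)$.*

*Proof.* The target has bounded dimension, so it suffices to bound the stalks of $Ra_!\mathrm{sgn}$. Use a base point to identify $\mathrm{Pic}^k_{\mathfrak m}$ with $G=\mathrm{Pic}^0_{\mathfrak m}$. Since $p>\deg\mathfrak m$, the kernel $H$ of $G\to\mathrm{Pic}^0C$ is a product of copies of $\mathbf G_m$ and $\mathbf G_a$. A character $\chi$ of $H(\mathbf F_q)$, for any sufficiently divisible $q$, defines a rank one sheaf $\mathcal L_\chi$ through the Lang isogeny. Extending $\chi$ to $G(\mathbf F_q)$ extends this sheaf to $G$.

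*Step 1. On each coset of $H$, the complex $Ra_!\mathrm{sgn}\otimes\mathcal L_\chi$ has no compactly supported cohomology above degree $k+O(1)$, uniformly in $\chi$.*

Since $\mathcal L_\chi$ is multiplicative, $a^*\mathcal L_\chi$ is the descent of $\mathcal L^{\boxtimes k}$ for a rank one sheaf $\mathcal L$ on $C^\circ$. Let $j:C'\hookrightarrow C$ be the largest open set on which $\mathcal L$ is unramified. Then $j_!\mathcal L=Rj_*\mathcal L$.

Let $\mathcal G$ be the extension of $\mathrm{sgn}\otimes a^*\mathcal L_\chi$ to $\mathrm{Conf}_kC'$, and let $u:\mathrm{Conf}_kC'\hookrightarrow\mathrm{Sym}^kC$ be the inclusion. The sheaf $u_!\mathcal G$ is the sign part of the direct image of $(j_!\mathcal L)^{\boxtimes k}$. The same holds with $\mathcal L$ replaced by its dual. Verdier duality therefore gives $u_!\mathcal G=Ru_*\mathcal G$. Hence $Rb_!\mathcal G=Rb_*\mathcal G$ for the map $b:\mathrm{Conf}_kC'\to\mathrm{Pic}^kC$.

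For $k\ge2g(C)+2$, the source of $b$ is the complement of a relatively ample divisor in a projective bundle. So $b$ is affine, and Artin vanishing gives $R^ib_!\mathcal G=0$ for $i>k$. For all $k$, it follows that $Rb_!\mathcal G$ lies in degrees at most $k+c$, where $c=2g(C)+2$.

The complement of $\mathrm{Conf}_kC^\circ$ in $\mathrm{Conf}_kC'$ is stratified by copies of $\mathrm{Conf}_{k'}C^\circ$ with $k'<k$. By induction on $k$, the long exact sequence gives the same bound $k+c$ for $\mathrm{Conf}_kC^\circ\to\mathrm{Pic}^kC$. Taking stalks proves Step 1.

*Step 2. Let $\mathcal K$ be a complex on $H$, defined over a finite field. If $H^i_c(H,\mathcal K\otimes\mathcal L_\chi)=0$ for all $i>h$ and all $\chi$, then $\mathcal H^i\mathcal K=0$ for $i>h$.*

By projecting to one factor at a time, we may assume $\dim H=1$. For $\mathbf G_a$ the claim follows from Fourier inversion.

For $\mathbf G_m$, let $\mathcal H^s$ be the top nonzero cohomology sheaf, and suppose $s>h$. In the hypercohomology spectral sequence, the groups $H_c^1$ and $H_c^2$ of $\mathcal H^s\otimes\mathcal L_\chi$ survive, so they vanish. For all but finitely many Kummer sheaves $\mathcal L_\chi$ we have $H^2_c(\mathcal H^{s-1}\otimes\mathcal L_\chi)=0$. Then $H_c^0(\mathcal H^s\otimes\mathcal L_\chi)$ also survives and vanishes.

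Thus $\mathcal H^s$ has no punctual sections and has Euler characteristic zero. By the Grothendieck–Ogg–Shafarevich formula it is lisse and tame. By the local monodromy theorem it has a Kummer quotient $\mathcal L_\chi^{-1}$ of finite order. But then $H_c^2(\mathcal H^s\otimes\mathcal L_\chi)\ne0$, a contradiction.

Steps 1 and 2 together prove the proposition. ∎

## 5. The Vassiliev tower and its Fourier transform

Let $\pi:\{(f,x):x\in\operatorname{Sing}f\}\to V$ be the projection. Define
$$F=\operatorname{fib}(1_V\to R\pi_*\Lambda),\qquad P_K=\mathrm{Sym}^KF=(F^{\otimes K})^{\mathfrak S_K},\qquad A_K=\textstyle\int_VP_K.$$
This is a form of Vassiliev's complex, truncated at $K$ points; compare [DH]. The map $F\to1_V$ gives transition maps $P_{K+1}\to P_K$. On $U_d$ we have $P_K=\Lambda$, and at $f\in\Sigma$ we have $F_f=\widetilde{R\Gamma}(\operatorname{Sing}f)[-1]$. So there is a triangle of towers
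$$\textstyle\int_V1_{U_d}\to A_K\to\int_V(P_K\otimes1_\Sigma).\tag{5.1}$$

Call a tower $(E_K)$ *null in degree $i$* if there is a bounded $b$ such that $H_i(E_{K+b})\to H_i(E_K)$ is zero whenever
$$\alpha d\le K\le K+b<(\alpha+1)d.$$
An extension of boundedly many towers that are null in degree $i$ is again null in degree $i$, since the values of $b$ add.

Let $\Phi(G)=R\mathrm{pr}_{V!}(G\otimes\mathcal L_\psi(r(f)))$ be the unshifted Fourier transform from $V^*$ to $V$. It is an equivalence, it takes $!$-convolution to tensor product, and $\int_V\Phi(G)$ is the stalk $G_0$ [La].

Let $\tau:J^*\to V^*$ be the natural map from the total space, and let $D$ be its image. The map $\tau$ is proper, and it is injective off the zero section. So the points of $D$ are the distributions supported at no more than one point. Integration along the fibres of $J^*$ gives $\Phi(R\tau_*\Lambda\langle n+1\rangle)=R\pi_*\Lambda$. Hence $F=\Phi(\mathcal F)$, where
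$$\mathcal F=\operatorname{fib}\big(1_{\{0\}}\to R\tau_*\Lambda\langle n+1\rangle\big)\tag{5.2}$$
is supported on $D$.

Let $\mathcal A$ be a set of distributions. Let $\Omega_K(\mathcal A)\subset D^K$ consist of the tuples whose sum, *taken as a distribution*, lies in $\mathcal A$. When these sets are locally closed, define
$$P_K(\mathcal A)=\Phi\Big(R\,\mathrm{sum}_!\big(\mathcal F^{\boxtimes K}|_{\Omega_K(\mathcal A)}\big)\Big)^{\mathfrak S_K},\qquad A_K(\mathcal A)=\textstyle\int_VP_K(\mathcal A).$$
Here $\mathrm{sum}$ is addition in $V^*$. Applying $\mathcal F\to1_{\{0\}}$ in the last factor makes these into towers. The set of all distributions gives back $P_K$. Open–closed decompositions give triangles of towers, and $A_K(\mathcal A)$ depends only on the relations in $\mathcal A$.

For closed $Y\subset X$, the condition that the sum be supported on $Y$ is closed, also when $Y$ varies in a family. To see this, lift to $(J^*)^K$. The condition becomes the union, over partitions of $\{1,\dots,K\}$, of the following closed conditions: in each block the base points coincide, and either they lie on $Y$ or the vectors sum to zero. In particular, the construction applies to $\{0\}$ and to $\mathcal A_\Gamma$.

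**Lemma 5.1.** *The complex $P_K(\mathcal A)$ has a filtration with graded pieces indexed by $0\le k\le K$. The $k$-th piece is the direct image on $V$ whose stalk at $f$ is*
$$R\Gamma_c\big(\{(Z,r):Z\in\mathrm{Conf}_kX,\ r\in J_Z^*\cap\mathcal A\},\ \mathrm{sgn}\otimes\mathcal L_\psi(r(f))\big)\langle(n+1)k\rangle[-k].\tag{5.3}$$
*The corresponding piece of $A_K(\mathcal A)$ is*
$$R\Gamma_c\big(\{(Z,r):Z\in\mathrm{Conf}_kX,\ r\in R(Z)\cap\mathcal A\},\ \mathrm{sgn}\big)\langle(n+1)k\rangle[-k].\tag{5.4}$$

*Proof.* Filter each factor $\mathcal F$ by (5.2). The $k$-th piece is the sign part of the analogue of (5.3) for ordered tuples $(x_i,r_i)\in(J^*)^k$.

Over a point of $X^k$ with $x_1=x_2$, the coordinate $r_1-r_2$ is unconstrained and does not occur in $r(f)$. The transposition negates this coordinate and fixes $r_1+r_2$ and all other coordinates. It therefore acts trivially on the cohomology of the fibre. So the diagonals contribute nothing to the sign part. This gives (5.3), and integration over $V$ gives (5.4). ∎

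By (5.4) and (2.1), restriction to the tuple $(0,\dots,0)$ identifies $A_K(\{0\})$ with $\mathrm{Sym}^K\mathcal F_0$. The map $\Lambda\to R\Gamma(X)\langle n+1\rangle$ is zero for degree reasons. Hence
$$A_K(\{0\})=\bigoplus_{k\le K}\mathrm{Sym}^k\big(R\Gamma(X)(n+1)[2n+1]\big).\tag{5.5}$$
This tower is constant in homological degrees at most $K$. By Poincaré duality, its value there is dual to the algebra in Theorem A.

## 6. The truncation error

**Proposition 6.1.** *The tower $\int_V(P_K\otimes1_\Sigma)$ is null in all degrees at most $ne_0d$.*

*Proof.* We divide $\Sigma$ into boundedly many strata.

*(i) A locus of large codimension.* Let $B$ be the closure of the union of the spaces $V_Z$ with $|Z|=\beta d$ and $\delta(Z)=0$. It has codimension at least $\beta d$. The stalks of $P_K$ lie in degrees at most $(2n+1)K$. So $B$ contributes a complex with
$$\operatorname{conn}\ \ge\ 2\beta d-(2n+1)K\ \ge\ K\ >\ ne_0d.$$

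We claim that $f\in B$ whenever $\operatorname{Sing}f$ contains a reduced curve of degree greater than $5\beta$. We may assume that this curve has at most $5\beta+1$ components $Y_j$. Form $Z$ from $\beta d$ general points on it, taking at most $d\deg Y_j/4$ points on $Y_j$.

An irreducible curve $Y$ of degree at most $3\beta$ contains only boundedly many of the points chosen on components $Y_j\ne Y$. This is because $Y$ moves in a family of bounded dimension and meets each such $Y_j$ in a finite set. So $|Z\cap Y|\le d\deg Y/4+O(1)$. Lemma 3.2 gives $\delta(Z)=0$, which proves the claim.

*(ii) Other sections with infinitely many singular points.* For $f\notin B$, the positive-dimensional part $Y_f$ of $\operatorname{Sing}f$ is empty or a curve of degree at most $5\beta$. By properness of Chow varieties, the set $\{(f,x):x\in Y_f\}$ is closed in $(V\setminus B)\times X$.

Fix a complete flag $H_0\subset\dots\subset H_M=\mathbf P^M$. Stratify by the least $j$ such that $Y_f\cap H_j\ne\emptyset$. On such a stratum, $Y_f\cap H_j$ misses a hyperplane of $H_j$. It is therefore finite, with between $1$ and $5\beta$ points.

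Define $F'$ in the same way as $F$, using $Y_f\cap H_j$ in place of $\operatorname{Sing}f$. Its stalks are $\Lambda^s[-1]$ with $s<5\beta$, so $\mathrm{Sym}^{5\beta}F'=0$. The map $F\to\Lambda$ factors through $F'$. Hence, on this stratum, $P_{K+5\beta}\to P_K$ factors through $P_K\otimes\mathrm{Sym}^{5\beta}F'=0$.

*(iii) Sections with finitely many singular points.* Here $P_K$ is concentrated in degree $K$. It is supported on sections with at least $K+1$ singular points. It suffices to show that these sections have codimension at least $K-O(1)$, for then this stratum contributes a complex with $\operatorname{conn}\ge K-O(1)>ne_0d$.

Consider pairs $(f,Z)$ with $\operatorname{Sing}f$ finite, $Z\subset\operatorname{Sing}f$ and $|Z|=K+1$. The pairs with $\delta(Z)=0$ have dimension at most $N-|Z|$.

If $\delta(Z)>0$, choose $r\in R(Z)$ with maximal support and put $\Gamma=\Gamma(r)$. Then $R(Z)=R(Z\cap\Gamma)$. Let $k_i=|Z\cap\Gamma_i^\circ|$. Either $f|_{C_i}$ or $df|_{C_i}$ is a nonzero section vanishing at these points, so $k_i\le d_i+O(1)$. By Lemma 3.1(a) and (3.1), the map $V\to J_{Z\cap\Gamma}$ has rank at least $n\sum k_i-O(1)$. Thus $\delta(Z)\le\sum k_i+O(1)$.

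Such sets $Z$ depend on at most $n|Z|-(n-1)\sum k_i+O(1)$ parameters. Since $n\ge2$, these pairs have dimension at most $N-|Z|+O(1)$. ∎

## 7. The contribution of one curve

**Proposition 7.1.** *Let $\Gamma\subset X$ be a reduced curve of degree $e\le3\beta$, and let $K\le\beta d$.*

1. *If $\Gamma$ is elementary, then $A_K(\mathcal A_\Gamma)=0$.*
2. *The tower $A_K(\mathcal A_\Gamma)$ is null in degrees less than $ned-O(1)$.*
3. *If $K\le ed/2+d/4$, then $\operatorname{conn}A_K(\mathcal A_\Gamma)\ge ned-O(1)$.*

*Proof of 1.* Choose $y$ as in Lemma 3.3. Stratify the space in (5.4) by $k_1=|Z\cap(\Gamma_1\setminus y)|$. By Lemma 3.2, only strata with $k_1\ge2$ occur. Work fibrewise over the remaining points of $Z$.

For every subcurve $\Gamma'\subset\Gamma$, including the empty one, Lemma 3.3 shows that the spaces $R(Z\cap\Gamma')$ form a vector bundle over $\mathrm{Conf}_{k_1}\mathbf A^1$. By (2.1), this bundle has no compactly supported cohomology with coefficients in $\mathrm{sgn}$. Our fibre is the bundle for $\Gamma$ with the bundles for its proper subcurves removed, and the latter meet only in the zero section. So the cohomology of our fibre also vanishes. ∎

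For parts 2 and 3, let $U_\Delta\subset V$ be the open set of sections that are nonsingular along $\Delta$. Let $D_{i,k}$ be the complex on $V$ defined as in (5.3), but using the pairs $(Z,r)$ with $Z\in\mathrm{Conf}_k\Gamma_i^\circ$ and $0\ne r\in J_Z^*$.

**Lemma 7.2.** *Let $f_0\in V$. Then $\int_{f_0+V_i}D_{i,k}=0$ for $k\le d_i/2-O(1)$. If $f_0\in U_\Delta$ or $k\le d_i$, then*
$$\operatorname{conn}\textstyle\int_{f_0+V_i}D_{i,k}\ge nd_i-O(1).$$

*Proof.* In the first range $V_i\to J_Z$ is onto. So every $r\ne0$ is nonzero on $V_i$, and the integral vanishes.

Now suppose $k\ge d_i/2-O(1)$. The complex $D_{i,k}$ is the fibre of the restriction map from the complex for all $r$ to the complex for $r=0$. By (2.1), the latter has $\operatorname{conn}\ge2nk-1\ge nd_i-O(1)$. The integral of the former is
$$R\Gamma_c(I,\mathrm{sgn})\langle\dim V_i\rangle[-k],\qquad I=\{(Z,f):Z\in\mathrm{Conf}_k\Gamma_i^\circ,\ f\in(f_0+V_i)\cap V_Z\}.\tag{7.1}$$
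If $f_0\in U_\Delta$, then no $f\in f_0+V_i$ is singular along all of $\Gamma_i$. In that case $I$ is empty for $k>d_i+O(1)$. Under either hypothesis, we may therefore assume $k\le d_i+O(1)$.

The fibre $I_Z$ is empty or an affine space. We claim that whether it is empty, and its dimension, depend only on the class of $Z$ in $\mathrm{Pic}^k_{\mathfrak m_i}(C_i)$. We use Lemma 3.1(b).

* Suppose $2k\le d_i$. The conditions on normal derivatives along $Z$ are independent and can always be met. So $I_Z$ maps onto
$$\{w\in H^0(\mathcal O_{C_i}(d)(-2Z)):w|_{\mathfrak m_i}=f_0|_{\mathfrak m_i}\},$$
with fibres of dimension independent of $Z$.
* Suppose $2k>d_i$. Every $f\in I_Z$ vanishes on $C_i$. Unless $I$ is empty, we may choose $f_0$ in its coset to vanish on $C_i$. Then $I_Z$ maps onto
$$\{w\in H^0(\mathcal N_i(d)(-Z)):w|_{\mathfrak m_i}=df_0|_{\mathfrak m_i}\},$$
again with fibres of dimension independent of $Z$.

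Both displayed spaces depend only on $\mathcal O(Z)$ with its trivialization along $\mathfrak m_i$. This proves the claim.

Thus $I$ is stratified by affine bundles over sets of the form $a^{-1}Y$. By (3.1), the codimension $c$ of a nonempty $I_Z$ in $f_0+V_i$ is at least $d_i+(n-1)k-O(1)$. By Proposition 4.1, each stratum contributes to (7.1) a complex with
$$\operatorname{conn}\ \ge\ 2c-2k-O(1)\ \ge\ 2d_i+(2n-4)k-O(1)\ \ge\ nd_i-O(1).\qquad∎$$

*Proof of Proposition 7.1, parts 2 and 3.* Take $\mathcal A=\mathcal A_\Gamma$ in (5.3). Stratify by the set $Z\cap\Delta$ and by the numbers $k_i=|Z\cap\Gamma_i^\circ|$ and $b=|Z\setminus\Gamma|$. The piece belonging to a stratum is
$$R\Gamma_c(\mathrm{Conf}_b(X\setminus\Gamma),\mathrm{sgn})\langle(n+1)b\rangle[-b]\ \otimes\bigotimes_{x\in Z\cap\Delta}1_{V_{\{x\}}}[-1]\ \otimes\ \bigotimes_iD_{i,k_i}.$$
The first factor has $\operatorname{conn}\ge0$, by dimension. The second is constant on cosets of $\sum V_i$ and lowers connectivity by $O(1)$. The complex $D_{i,k_i}$ is invariant under translation by $V_j$ for $j\ne i$. Hence the Künneth formula gives
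$$\int_{f_0+\sum V_i}\ \bigotimes_iD_{i,k_i}=\bigotimes_i\int_{f_0+V_i}D_{i,k_i}.\tag{7.2}$$

By Lemma 7.2, this vanishes unless every $k_i\ge d_i/2-O(1)$. If $K\le ed/2+d/4$, these inequalities force every $k_i\le d_i$. Lemma 7.2 then applies to every coset, and integrating over $V/\sum V_i$ proves part 3.

For arbitrary $K$, the set $U_\Delta$ is a union of cosets. So (7.2) and Lemma 7.2 give
$$\operatorname{conn}\textstyle\int_V\big(P_K(\mathcal A_\Gamma)\otimes1_{U_\Delta}\big)\ge ned-O(1).\tag{7.3}$$

For $x\in\Delta$, the map $\mathcal F\to1_{\{0\}}$ factors through
$$\mathcal F^x=\operatorname{fib}\big(1_{\{0\}}\to1_{J_x^*}\langle n+1\rangle\big),\qquad\text{where}\quad\Phi(\mathcal F^x)=1_{V\setminus V_{\{x\}}}.$$
The set $\mathcal A_\Gamma$ is invariant under adding elements of $J_x^*$. Therefore
$$\Omega_{K+1}(\mathcal A_\Gamma)\cap(D^K\times J_x^*)=\Omega_K(\mathcal A_\Gamma)\times J_x^*.$$
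It follows that $P_{K+1}(\mathcal A_\Gamma)\to P_K(\mathcal A_\Gamma)$ factors through $P_K(\mathcal A_\Gamma)\otimes1_{V\setminus V_{\{x\}}}$. Using each $x\in\Delta$ once, we see that $P_{K+|\Delta|}(\mathcal A_\Gamma)\to P_K(\mathcal A_\Gamma)$ factors through $P_K(\mathcal A_\Gamma)\otimes1_{U_\Delta}$. Part 2 now follows from (7.3). ∎

## 8. Proof of Theorem A

For $1\le e\le3\beta$, let $\mathcal A_e$ be the set of relations $r$ as in Lemma 3.2 with $\deg\Gamma(r)=e$. The condition $\deg\Gamma(r)\le e$ is closed, by §5 and properness of Chow varieties. So the fibre of $A_K\to A_K(\{0\})$ is an extension of the towers $A_K(\mathcal A_e)$.

Consider pairs consisting of a tuple in $\Omega_K(\mathcal A_e)$ and an effective $1$-cycle of degree $e$ on $X$ containing the support of its sum. By Lemma 3.2, the space of such pairs maps properly and bijectively to $\Omega_K(\mathcal A_e)$. Push forward from this space to the Chow variety. We obtain a tower of complexes $\mathcal T_K$ with
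$$A_K(\mathcal A_e)=R\Gamma(\mathrm{Chow}_e(X),\mathcal T_K).$$
The stalk of $\mathcal T_K$ is $A_K(\mathcal A_\Gamma)$ at a reduced curve $\Gamma$, and zero at other cycles.

For $e<e_0$, these stalks vanish by Proposition 7.1(1).

For $e\ge e_0$, Proposition 7.1(2) shows that a transition map of bounded length is zero on $\mathcal H^{-i}\mathcal T_K$ for $i<ned-O(1)$. The Chow variety has bounded dimension, so the hypercohomology spectral sequence has boundedly many columns. Hence $A_K(\mathcal A_e)$ is null in degrees less than $ned-O(1)$.

Combine this with (5.1) and Proposition 6.1. The cone of
$$\textstyle\int_V1_{U_d}\to A_K(\{0\})\tag{8.1}$$
is null in degrees less than $ne_0d-O(1)$. By (5.5), its transition maps are isomorphisms in these degrees. So its homology vanishes there, and (8.1) is an isomorphism on $H_i$ for $i<ne_0d-O(1)$.

This proves Theorem A for large $d$. Enlarging $C$ covers the remaining $d$. ∎

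## 9. Proof of Theorem B

Let $X=\mathbf P^n$. For $K\geq n+1$, the complex (5.5) is independent of $K$ and has the Betti numbers of $\mathrm{GL}_{n+1}$. Part 1 follows from Theorem A and [PS].

For the other parts we work over $\mathbf F_p$ and fix $K=\lfloor7d/4\rfloor$. The multiplicative constants in estimates as $q\to\infty$ may depend on $d$ and $p$. Terms $O(1)$ in degrees and exponents still depend only on $n$.

### 9.1. Reduction to a finite sum

A relation supported on at most $K$ points has $\deg\Gamma(r)\le3$. Proposition 7.1(1) and (3), integrated over the Chow variety, show that the fibre of $A_K\to A_K(\{0\})$ has $\operatorname{conn}\ge3nd-O(1)$. Comparing with (8.1), we see that the same bound holds for the third term $\int_V(P_K\otimes1_\Sigma)$ of (5.1).

On $\Sigma$, the complex $F$ has weights at most $-1$. So $P_K$ has weights at most $-K$ there. By Deligne [D2], the group $H_i$ of this third term has weights at most $-i-K$. Therefore
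$$H_*(U_d)\to H_*(A_K)\ \text{ is an isomorphism in weights greater than }-(3n+\tfrac74)d+O(1).\tag{9.1}$$

Put $t=q^{-n-1}$. For $Z$ defined over $\mathbf F_q$, let $\mu(Z)=(-1)^{\#\{\text{closed points of }Z\}}$. The trace formula and (5.4) give
$$\frac{\#U_d(\mathbf F_q)}{q^N}=\sum_{|Z|\le K}\mu(Z)\,t^{|Z|}\,\#R(Z)(\mathbf F_q)+O\big(q^{-(3n/2+7/8)d+O(1)}\big).\tag{9.2}$$

Sort the relations by $\Gamma(r)$. The zero relation contributes $\prod_{i=1}^{n+1}(1-q^{-i})$. Curves of degree $1$ or $2$ contribute zero, by Proposition 7.1(1). A curve $\Gamma$ of degree $3$ contributes $\sum_{a+b\le K}c_a\gamma_bt^{a+b}$, where
$$c_a=\sum_{Z\subset\Gamma,\ |Z|=a}\mu(Z)\,\#\{r\in R(Z)(\mathbf F_q):\Gamma(r)=\Gamma\},$$
and $\sum\gamma_bx^b$ is the reciprocal of the zeta function of $\mathbf P^n\setminus\Gamma$.

We may restrict to those $Z$ for which every $k_i=|Z\cap\Gamma_i^\circ|$ is at least $d_i/2-O(1)$. Then every $k_i\le4d_i/5$. For such $Z$ and any subcurve $\Gamma'\subset\Gamma$,
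$$\delta(Z\cap\Gamma')=h^1\big(\Gamma',I_Z^2\mathcal O_{\Gamma'}(d)\big).\tag{9.3}$$
Indeed, forms vanishing on $\Gamma'$ realize all jets along $Z\cap\Gamma'$ that restrict to zero on $\Gamma'$. This follows from Serre vanishing at the points of $\Delta$, and then from Lemma 3.1 at the other points. Moreover, $V\to H^0(\mathcal O_{\Gamma'}(d))$ is onto and $H^1(\mathcal O_{\Gamma'}(d))=0$.

### 9.2. Curves other than smooth plane cubics

Suppose $\Gamma$ has degree $3$ and is not a smooth plane cubic. It is a twisted cubic, a singular irreducible plane cubic, a conic together with a line, or three lines. In each case, every component of its normalization is $\mathbf P^1$, and the conductor has degree at most $2$ on each component.

By inclusion–exclusion and (9.3), the number of relations counted in $c_a$ depends only on $Z\cap\operatorname{Sing}\Gamma$ and on the ray class of the rest of $Z$ modulo the conductor. By (3.1), this number is at most $q^{2a-3d+O(1)}$.

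A ray class character on $\mathbf P^1$ with conductor of degree at most $2$ has $L$-function equal to $1$ or to a twisted zeta function. After boundedly many Euler factors are removed, its reciprocal has coefficients $O(q^{O(1)})$ in degrees at most $K$. By orthogonality of characters, the sum of $\mu$ over a ray class is $O(q^{O(1)})$.

The number of ray classes of a given multidegree and the number of curves $\Gamma$ are also $O(q^{O(1)})$. Since $a\ge3d/2-O(1)$ and $\gamma_bt^b=O(1)$, these curves contribute in total
$$O\big(q^{-(3n/2+3/2)d+O(1)}\big).$$
This is absorbed by the error term in (9.2).

### 9.3. Smooth plane cubics

Let $\Gamma$ be a smooth plane cubic with Jacobian $E$. Let $s_v$ be the trace of Frobenius on $\mathrm{Sym}^vH^1(E)$. Put
$$h=\#E(\mathbf F_q)=q+1-s_1,\qquad\eta=\#E[2](\mathbf F_q).$$
The reciprocal of the zeta function of $\Gamma$ is
$$\frac{(1-x)(1-qx)}{1-s_1x+qx^2}=1-h\sum_{a\ge1}s_{a-1}x^a.$$
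The nontrivial characters of $E(\mathbf F_q)$ have $L$-function $1$. So the sum of $\mu$ over any divisor class of degree $a\ge1$ is $-s_{a-1}$.

By (9.3), $\delta(Z)=h^1(\mathcal O_\Gamma(d)(-2Z))$. If $2a=3d$, exactly $\eta$ rational divisor classes satisfy $\mathcal O(2Z)\cong\mathcal O(d)$. Hence
$$c_a=\begin{cases}0&2a<3d,\\-(q-1)\,\eta\,s_{a-1}&2a=3d,\\-(q^{2a-3d}-1)(q+1-s_1)\,s_{a-1}&2a>3d.\end{cases}\tag{9.4}$$
We also have
$$\sum_b\gamma_bt^b=(1-s_1t+qt^2)\prod_{i=2}^n(1-q^it).\tag{9.5}$$

For a function $\phi$ of $E$, put $[\phi]=\sum_{E/\mathbf F_q}\phi(E)/\#\mathrm{Aut}(E)$. Counting cubics with a marked rational point shows that the sum of $\phi$ over all smooth plane cubics in $\mathbf P^n$ is
$$\#\mathrm{Gr}(3,n+1)(\mathbf F_q)\cdot\#\mathrm{PGL}_3(\mathbf F_q)\cdot[\phi]=q^{3n+2}(1+O(q^{-1}))\,[\phi].\tag{9.6}$$
For even $v>0$, the Eichler–Shimura theorem [D1] and the trace formula give
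$$[s_v]=-T_{v+2}(q)-1,\qquad[\eta s_v]=-T_{v+2}(q)-T'_{v+2}(q)-3.\tag{9.7}$$
For odd $v$, both sums vanish by quadratic twisting. The representations underlying $T_{v+2}$ and $T'_{v+2}$ are pure of weight $v+1$.

Expand $\sum c_a\gamma_bt^{a+b}$ into monomials $q^us_v$ and $q^u\eta s_v$, using $s_1s_v=s_{v+1}+qs_{v-1}$. Call $u+v/2$ the *size* of such a monomial. Only monomials with even $v$ matter. They have integral size, and by (9.7) their sums $[\,\cdot\,]$ are $O(q^{\mathrm{size}+1/2})$.

Increasing $a$ by one lowers the largest size in $c_at^a$ by at least $1/2$. Multiplying by a term of (9.5) other than $1$ lowers the size by at least $1$. Put $j=\kappa-2$. From (9.4) we read off the even monomials of largest size:

| $d\bmod4$ | $3d$ | values of $a$ | even monomials of largest size |
|---|---|---|---|
| 0 | $2j$ | $j+1$ | $-q^3t^{j+1}s_j$ |
| 1 | $2j+3$ | $j+2,\ j+3$ | $t^{j+2}\big(q^2s_j+qs_{j+2}-q^{3-n}s_{j+2}\big)$ |
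| 2 | $2j+2$ | $j+1$ | $-q\,t^{j+1}\eta s_j$ |
| 3 | $2j+1$ | $j+1$ | $-q^2t^{j+1}s_j$ |

In the second row, the last two terms cancel if $n=2$. If $n\ge3$, the last term has smaller size and may be dropped.

Applying (9.6) and (9.7) gives $q^{-m}\big(\Theta(q)+O(q^{(\kappa-3)/2})\big)$. The term $q^{-m}\Theta(q)$ is pure of weight $-w$, where
$$w=2m-\kappa+1=(3n+\tfrac32)d+O(1).$$
For large $d$, the error in (9.2) is therefore absorbed. This proves the formula in part 3.

Up to sign, $\Theta$ is the trace of an actual representation containing the one attached to $S_\kappa(\mathrm{SL}_2(\mathbf Z))$. This representation is nonzero for large $d$. Since $w$ is odd, the point count is not a polynomial.

### 9.4. Locating the classes

Power sums determine Frobenius eigenvalues with their signed multiplicities. So, for every large $p$, part 3 shows that Frobenius has trace $p^{-m}\Theta(p)$ on the virtual representation
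$$\sum_i(-1)^i\,\mathrm{Gr}^W_{-w}H_i(U_{d,\overline{\mathbf Q}}).$$
By Chebotarev's theorem, for each eigenform $g\in S_\kappa(\mathrm{SL}_2(\mathbf Z))$, a Tate twist of its representation occurs in some $\mathrm{Gr}^W_{-w}H_i(U_d)$.

It remains to bound $i$. The stable part (5.5) has bounded weights, so (8.1) gives $i\ge3nd-O(1)$.

By (9.1), the weight $-w$ occurs in $H_i(A_K)$. It therefore occurs in $H_i$ of a piece (5.4) belonging to nonzero relations. These relations have $\deg\Gamma(r)=3$, because smaller degrees contribute zero. Hence $k\ge3d/2-O(1)$. By [D2], the group $H_i$ of (5.4) has weights at most $-i-k$. Thus
$$i\le w-k\le3nd+O(1).$$
Dualizing and applying [PS] proves part 2. ∎
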